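\documentclass{amsart}
\usepackage{amsfonts, amssymb, amsmath, amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\T{{\mathbb T}}
\def\E{{\mathcal E}}

\begin{document}
\title{A sharp substitute for the Hardy--Littlewood majorant property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
If $q>2$ is not an even integer then the $L^q$ norm of $\widehat f$ can be much larger than that of $\widehat{|f|}$. We prove that nevertheless $\|\widehat f\,\|_q^2\le\|\,\widehat{|f|}\,\|_q\|f\|_{q'}$ for all $q\ge 8/3$, with optimal exponents when $q\le3$. For $8/3\le q\le3$ we go on to show that the Hardy--Littlewood majorant constant for subsets of $\{1,\dots,N\}$ has order $N^{(q-2)/(2q^2)}$. When $q<3$ this is smaller, by a power of $N$, than the classical interpolation bound. In the same range we obtain a Stein--Tomas theorem for bounded densities whose only hypothesis is that the Fourier transform of the measure lies in $L^q$, and we find the exact rate at which a heat-flow monotonicity considered by Bennett, Bez and Carbery fails.
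\end{abstract}
\maketitle

Let $G$ be a second countable locally compact abelian group, such as $\R^d$ or $\Z^d$, and normalise the Haar measures on $G$ and $\widehat G$ so that Plancherel's theorem holds. A complex Borel measure $\nu$ on $G$ has total variation $\|\nu\|$ and Fourier transform
\[
\widehat\nu(\xi)=\int_G\overline{\xi(x)}\,d\nu(x).
\]
We write $e(x)=e^{2\pi ix}$ and $q'=q/(q-1)$. When $q$ is an even integer, multiplying out the norm gives the \emph{majorant property}
\begin{equation}\label{e:maj}
\|\widehat\nu\|_q\le\|\widehat\mu\|_q\qquad\text{whenever }|\nu|\le\mu .
\end{equation}
Hardy and Littlewood \cite{HL} found that \eqref{e:maj} is false on $\Z$ for $q=3$. For any $q>2$ that is not an even integer, Boas \cite{Boas} showed that it is false and Bachelis \cite{Bac} that no constant factor repairs it. Our aim is to find an inequality that can take its place.

\begin{theorem}\label{t:main}
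Let $q\ge8/3$. Then
\begin{equation}\label{e:half}
\|\widehat f\,\|_q^2\le\|\,\widehat{|f|}\,\|_q\,\|f\|_{q'}
\end{equation}
for all $f\in L^{q'}(G)$. Moreover, if $\mu$ is a finite positive measure and $|\nu|\le\mu$ then
\begin{equation}\label{e:ST}
\|\widehat\nu\|_{2q-2}^{2q-2}\le\|\nu\|^{q-2}\,\|\widehat\mu\|_q^q .
\end{equation}
\end{theorem}

Inequality \eqref{e:half} is the geometric mean of the Hausdorff--Young inequality and the generally false inequality \eqref{e:maj}. It implies the former and strengthens it. For $q\le3$ its exponents are optimal on $\Z$ and on $\R^d$: there is no bound $\|\widehat f\,\|_q\le C\|\,\widehat{|f|}\,\|_q^\vartheta\|f\|_{q'}^{1-\vartheta}$ with $1/2<\vartheta\le1$. In the same range the Lebesgue exponent $2q-2$ in \eqref{e:ST} cannot be lowered.

The exponent $2q-2$ is that of the Stein--Tomas theorem. Suppose that a measure $\mu$ on $\R^d$ satisfies $\mu(B(x,\rho))\le C\rho^\beta$ and $|\widehat\mu(\xi)|\le C|\xi|^{-\beta/2}$, where $0<\beta<d$, and put $q=2d/\beta$. Then $f\mapsto\widehat{fd\mu}$ maps $L^2(\mu)$ to $L^{2q-2}$, by work of Mockenhaupt \cite{M2}, Mitsis \cite{Mit} and Bak and Seeger \cite{BS}. By \eqref{e:ST}, for bounded $f$ and $q\ge8/3$ the same exponent is reached under the single assumption $\widehat\mu\in L^q$.

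The quantitative majorant problem asks for the growth of
\[
B_q(N)=\sup_{\emptyset\ne\Lambda\subset\{1,\dots,N\}}\ \sup_{|a_n|\le1}\
\frac{\|\sum_{n\in\Lambda}a_ne(n\,\cdot)\|_{L^q(\T)}}{\|\sum_{n\in\Lambda}e(n\,\cdot)\|_{L^q(\T)}} .
\]
Mockenhaupt \cite{M1} pointed out that a bound $O(N^\epsilon)$ would imply the restriction conjecture. Green and Ruzsa \cite{GR} (for $q=3$) and Mockenhaupt and Schlag \cite{MS} ruled this out by showing that $B_q(N)\ge cN^\eta$ for some small $\eta>0$ when $q>2$ is not an even integer. In the other direction, interpolation between $L^2$ and $L^4$ gives
\begin{equation}\label{e:classical}
B_q(N)\le CN^{(q-2)(4-q)/(2q^2)},\qquad 2<q<4;
\end{equation}
see \cite{GR}. This exponent is largest at $q=8/3$, where it equals $1/16$. We show that it is not the true exponent for any $q\in(2,3)$, and we determine the true exponent on $[8/3,3]$.

\begin{theorem}\label{t:HL}
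If $8/3\le q\le3$ then, for some $c_q>0$ and all $N$,
\[
c_qN^{(q-2)/(2q^2)}\le B_q(N)\le3N^{(q-2)/(2q^2)} .
\]
If $2<q<8/3$ then the same lower bound holds, and $B_q(N)\le3N^{\gamma}$ with
\[
\gamma=\frac{(q-2)(4-q)}{2q(7q-q^2-8)}<\frac{(q-2)(4-q)}{2q^2}.
\]
Furthermore, $B_q(N)\le 3N^{1/18}$ for every $q\ge2$.
\end{theorem}

Thus $1/18$ is the least exponent that serves for all sets and all $q\ge2$ at once.

We were led to these questions by a paper of Bennett, Bez and Carbery \cite{BBC}. For a finite positive measure $\mu$ on $\R^d$ and the heat kernel $H_t(x)=t^{-d/2}e^{-\pi|x|^2/t}$, the basic case of the quantity studied there is
\[
Q_q(t)=t^{d/(2q)}\|\widehat{H_t*\mu}\|_q .
\]
It is nondecreasing when $q$ is an even integer, and they showed that for every other $q>2$ it can decrease. This blocked a natural heat-flow route to Beckner's sharp Hausdorff--Young inequality \cite{Bec}. Other monotone quantities do lead to that inequality; see Janson \cite{J}, Ivanisvili and Volberg \cite{IV}, and Qiu and Xiong \cite{QX}. Our results measure how far $Q_q$ itself is from being monotone.

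\begin{theorem}\label{t:heat}
Let $d\in\N$, $8/3\le q\le3$ and $R\ge1$. The supremum of $Q_q(t)/Q_q(1)$, over $0<t\le1$ and nonzero finite positive measures $\mu$ supported in $\{|x|\le R\}$, is comparable to $R^{d(q-2)/(2q^2)}$, with constants depending only on $d$ and $q$.
\end{theorem}

We have not determined the order of $B_q(N)$ for $2<q<8/3$, and we do not know whether $8/3$ is the right threshold in Theorem \ref{t:main}. Some threshold is needed, however.

\begin{theorem}\label{t:fail}
There are a finite abelian group $G$ and a function $f$ on $G$ for which \eqref{e:half} fails for all $q>2$ sufficiently close to $2$.
\end{theorem}

Several ingredients come from earlier work. Lemma \ref{l:lower} is a form of the $TT^*$ argument of Tomas \cite{T}. The first step of Lemma \ref{l:upper}, which bounds the additive energy of a set of large values by a third moment, is used for Dirichlet polynomials by Guth and Maynard \cite{GM}, who build on Heath-Brown \cite{HB}. Our lower bound for $B_q(N)$ starts from the cone in three dimensions over a finite field, which Mockenhaupt and Tao \cite{MT} showed to have no extension estimate below $L^4$.

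Constants implicit in $\lesssim$ and $\asymp$ depend at most on $q$ and $d$.

\section*{Proof of Theorem \ref{t:main}}

For $q\ge3$, inequality \eqref{e:ST} can be extracted from the even integer case, and we do this in the Appendix. So let $2<q\le3$ and put
\[
r=r(q)=\begin{cases}2q-2&\text{if }q\ge8/3,\\ 2q(6-q)/(8-q)&\text{if }q\le8/3.\end{cases}
\]
We shall prove that
\begin{equation}\label{e:r}
\|\widehat\nu\|_r^r\le\|\nu\|^{r-q}\|\widehat\mu\|_q^q\qquad\text{whenever }|\nu|\le\mu .
\end{equation}
We may assume that $\|\nu\|=1$ and that $A:=\|\widehat\mu\|_q^q$ is finite.

Let $h>0$, and let $E\subset\widehat G$ be a compact set of measure $|E|>0$ on which $|\widehat\nu|\ge h$. Define
\[
\psi(x)=\int_E\overline{\xi(x)}\,d\xi\qquad\text{and}\qquad\E=\|1_E*1_{-E}\|_2^2=\|\psi\|_4^4 ,
\]
so that $\E$ is the additive energy of $E$. Note that $\|\psi\|_2^2=|E|$ and $\|\psi\|_\infty\le|E|$. The plan is to bound $\E$ from below and from above, using no information about $\mu$ except the value of $A$. The two bounds will be incompatible unless $E$ is small.

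\begin{lemma}\label{l:lower}
We have $h^{2q}|E|^4\le A\,\E$.
\end{lemma}
\begin{proof}
Let $\omega=\overline{\widehat\nu}/|\widehat\nu|$ on $E$ and $g(x)=\int_E\omega(\xi)\overline{\xi(x)}\,d\xi$. Then $h|E|\le\int_E|\widehat\nu|=\int g\,d\nu$. Put $\rho=1_E*1_{-E}$. By the Cauchy--Schwarz inequality,
\[
h^2|E|^2\le\int|g|^2d\mu=\int_E\int_E\omega(\xi)\overline{\omega(\xi')}\,\widehat\mu(\xi-\xi')\,d\xi\,d\xi'\le\int\rho\,|\widehat\mu|\le A^{1/q}\|\rho\|_{q'} .
\]
H\"older's inequality gives $\|\rho\|_{q'}\le\|\rho\|_1^{1-2/q}\|\rho\|_2^{2/q}=|E|^{2-4/q}\E^{1/q}$, and the lemma follows.
\end{proof}

\begin{lemma}\label{l:upper}
With $s=q/2$, we have $h^q\E^s\le A\int_G|\psi|^{3s}$.
\end{lemma}
\begin{proof}
The function $\sigma=1_E*1_E*1_{-E}$ is nonnegative. It satisfies $\int_E\sigma=\E$ and $\int\sigma(\xi)\overline{\xi(x)}\,d\xi=|\psi(x)|^2\psi(x)$. Therefore
\[
h^2\E\le\int\sigma|\widehat\nu|^2=\iint(|\psi|^2\psi)(x-y)\,d\nu(x)\,d\overline\nu(y)\le\int|\psi|^3\,d(\mu*\widetilde\mu),
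\]
where $\widetilde\mu$ is the reflection of $\mu$. The Fourier transform of $\mu*\widetilde\mu$ is the bounded function $|\widehat\mu|^2$, which has $L^s$ norm $A^{1/s}$, and $1<s<2$. By Plancherel's theorem and the Hausdorff--Young inequality, $\mu*\widetilde\mu$ has a density whose $L^{s'}$ norm is at most $A^{1/s}$. Hence $h^2\E\le A^{1/s}\||\psi|^3\|_s$, which is the claim.
\end{proof}

Suppose first that $q\ge8/3$, so that $3s\ge4$. Then $\int|\psi|^{3s}\le|E|^{3s-4}\E$, and Lemma \ref{l:upper} gives $h^q\E^{s-1}\le A|E|^{3s-4}$. Inserting the lower bound for $\E$ from Lemma \ref{l:lower}, we obtain
\[
h^{q(2s-1)}|E|^s\le A^s .
\]
If instead $q\le8/3$ then $2<3s\le4$, and H\"older's inequality gives $\int|\psi|^{3s}\le|E|^{2-3s/2}\E^{3s/2-1}$. Now $h^q\E^{1-s/2}\le A|E|^{2-3s/2}$, and Lemma \ref{l:lower} yields
\[
h^{q(3-s)}|E|^{2-s/2}\le A^{2-s/2}.
\]
In both cases we have shown that
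\begin{equation}\label{e:weak}
h^r|E|\le A .
\end{equation}

We pass from \eqref{e:weak} to \eqref{e:r} by taking tensor powers. Let $E_0$ be a compact set of positive measure on which $\widehat\nu$ does not vanish, and let $Z=\int_{E_0}|\widehat\nu|^r$. Let $m$ be the mean of the bounded function $\log|\widehat\nu|$ under the probability measure $Z^{-1}|\widehat\nu|^rd\xi$ on $E_0$. For $\epsilon>0$ and $J\in\N$ consider the compact set
\[
E=\Big\{(\xi_1,\dots,\xi_J)\in E_0^J:\ e^{J(m-\epsilon)}\le\prod_{i=1}^J|\widehat\nu(\xi_i)|\le e^{J(m+\epsilon)}\Big\}.
\]
When $J$ is large, the law of large numbers gives $Z^J/2\le e^{rJ(m+\epsilon)}|E|$. On the other hand, \eqref{e:weak} applied to $\nu^{\otimes J}$ and $\mu^{\otimes J}$ on $G^J$ gives $e^{rJ(m-\epsilon)}|E|\le A^J$. Letting $J\to\infty$ and then $\epsilon\to0$ shows that $Z\le A$. Since $E_0$ was arbitrary, \eqref{e:r} follows, and with it \eqref{e:ST}.

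It remains to deduce \eqref{e:half} for $q\ge8/3$. Suppose that $f\in L^1\cap L^2$ and $|f|\le b\in L^1$. The Cauchy--Schwarz inequality, Plancherel's theorem and \eqref{e:ST} give
\begin{equation}\label{e:CS}
\|\widehat f\,\|_q^{2q}\le\|\widehat f\,\|_2^2\,\|\widehat f\,\|_{2q-2}^{2q-2}\le\|f\|_2^2\,\|f\|_1^{q-2}\,\|\widehat b\|_q^q .
\end{equation}
If $|f|$ is constant on the set where $f\ne0$, then $\|f\|_2^2\|f\|_1^{q-2}=\|f\|_{q'}^q$. For such $f$ we therefore have $\|\widehat f\,\|_q^2\le\|\widehat b\|_q\|f\|_{q'}$.

Now let $f$ be an integrable simple function taking $k$ nonzero values. Then $f^{\otimes J}$ is a sum of at most $(J+1)^k$ disjointly supported functions of the kind just considered, each dominated by $b=|f|^{\otimes J}$. Consequently
\[
\|\widehat f\,\|_q^J\le(J+1)^k\big(\|\,\widehat{|f|}\,\|_q\|f\|_{q'}\big)^{J/2},
\]
and \eqref{e:half} follows on letting $J\to\infty$. Both sides of \eqref{e:half} are continuous on $L^{q'}(G)$ by the Hausdorff--Young inequality, so this completes the proof.\qed

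\section*{Proof of Theorem \ref{t:HL}}

We begin with the upper bounds. Let $\Lambda\subset\{1,\dots,N\}$, let $|a_n|\le1$, and write $D=\sum_\Lambda e(n\,\cdot)$ and $F=\sum_\Lambda a_ne(n\,\cdot)$. Since $|D(x)|\ge|\Lambda|/2$ for $|x|\le1/(3N)$, we have
\begin{equation}\label{e:peak}
|\Lambda|\le3N^{1/q}\|D\|_q .
\end{equation}
Suppose that $k\in\N$, that $2k\le q\le r$ with $r>2k$, and that $\|F\|_r^r\le|\Lambda|^{r-q}\|D\|_q^q$. By \eqref{e:peak} we then have $\|F\|_r^r\le(3N^{1/q})^{r-q}\|D\|_q^r$, while \eqref{e:maj} gives $\|F\|_{2k}\le\|D\|_q$. H\"older's inequality between $L^{2k}$ and $L^r$ now yields
\begin{equation}\label{e:gamma}
\|F\|_q\le3N^{\gamma}\|D\|_q,\qquad\text{where }\gamma=\frac{(q-2k)(r-q)}{q^2(r-2k)} .
\end{equation}

For $2<q\le3$, inequality \eqref{e:r} allows us to take $k=1$ and $r=r(q)$. This gives the two exponents in the theorem. The strict inequality stated there amounts to $(q-2)(4-q)>0$.

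To see that $1/18$ always works, we distinguish three ranges. On $[8/3,3]$ the exponent $(q-2)/(2q^2)$ increases to $1/18$. For $2<q\le8/3$ we have $r(q)\le10/3$, and $\gamma$ increases with $r$, so $\gamma\le(q-2)(10-3q)/(4q^2)\le1/20$. For $q\ge3$ we choose $k$ with $2k\le q\le2k+2$. Lemma \ref{l:even} in the Appendix lets us take $r=2k+2$, and then $\gamma\le1/(2q^2)\le1/18$. Finally, $B_2(N)=1$.

We turn to the lower bound, and fix $2<q\le3$. Let $\ell\ge5$ be a prime, let $\chi$ be the quadratic character modulo $\ell$, and put
\[
L=4\lceil\ell^{q-2}/4\rceil<2\ell,\qquad \Omega=\Z_\ell\times\Z_\ell\times\Z_L .
\]
We give $\Omega$ counting measure, so that norms on its dual are averages.

\begin{lemma}\label{l:cone}
There are a nonempty set $\Lambda\subset\Omega$ and a function $f$ with values $\pm1$ on $\Lambda$ and $0$ elsewhere such that $\|\widehat f\,\|_q\gtrsim\ell^{1/2-1/q}\|\widehat{1_\Lambda}\|_q$.
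\end{lemma}
\begin{proof}
We take the cone $\{(\lambda,\lambda z,\lambda z^2)\}$ in $\Z_\ell^3$ and round its last coordinate at random. Let
\[
K(\theta)=\frac1L\sum_{|j|<L/2}\Big(1-\frac{2|j|}L\Big)e(j\theta).
\]
This is a multiple of a Fej\'er kernel, and $0\le K\le1/2$. Define $b$ and $a$ on $\Omega$ by
\[
b(\lambda,\lambda z,m)=K\Big(\frac mL-\frac{\lambda z^2}\ell\Big),\qquad a(\lambda,\lambda z,m)=\chi(\lambda)\,b(\lambda,\lambda z,m)
\]
for $\lambda\ne0$, and let both vanish where the first coordinate is zero. To a frequency $(\xi_0,\xi_1,j)$, with $-L/2<j\le L/2$, attach the polynomial $P(z)=\xi_0+\xi_1z+jz^2$ over $\Z_\ell$. As $L<2\ell$, this polynomial is zero only at the zero frequency. Summing first in $m$ and then in $\lambda$, we find that
\begin{align*}
\widehat b(\xi_0,\xi_1,j)&=\Big(1-\frac{2|j|}L\Big)\,\ell\,\big(\#\{z:P(z)=0\}-1\big),\\
|\widehat a(\xi_0,\xi_1,j)|&=\Big(1-\frac{2|j|}L\Big)\,\ell^{1/2}\,\Big|\sum_z\chi(P(z))\Big| ,
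\end{align*}
where the second formula uses the Gauss sum.

Thus $\widehat b(0)=\ell(\ell-1)$ and $|\widehat b|\le\ell$ elsewhere, so
\[
\|\widehat b\|_q^q\le\frac{\ell^{2q}}{\ell^2L}+\ell^q\le2\ell^q .
\]
The polynomials $j(z-z_0)^2$ with $1\le j\le L/4$ and $z_0\in\Z_\ell$ make up a proportion $1/(4\ell)$ of all frequencies. At each of them $|\widehat a|\ge\frac12\ell^{1/2}(\ell-1)$. Hence $\|\widehat a\|_q\gtrsim\ell^{3/2-1/q}$.

Form $\Lambda$ by selecting each $y\in\Omega$ independently with probability $b(y)$, and let $f$ be the product of $1_\Lambda$ with $\chi$ of the first coordinate. Since $\mathbb Ef=a$, convexity gives $\mathbb E\|\widehat f\,\|_q\ge\|\widehat a\|_q$. At each frequency, $\widehat{1_\Lambda}-\widehat b$ is a sum of independent variables of mean zero and modulus at most $1$, with total variance at most $\sum b\le\ell^2$. Its fourth moment is therefore at most $3\ell^4+\ell^2$, and so $\mathbb E\|\widehat{1_\Lambda}\|_q\le4\ell$. It follows that $\|\widehat f\,\|_q-c\,\ell^{1/2-1/q}\|\widehat{1_\Lambda}\|_q$ has positive expectation for some absolute $c>0$. Any outcome for which it is positive will do.
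\end{proof}

To move this example to $\Z$ we use the Marcinkiewicz--Zygmund theorem \cite[Chapter X, \S7]{Z}. It states that if $1<q<\infty$ and $T$ is a trigonometric polynomial with frequencies in $\{0,\dots,M-1\}$, then
\begin{equation}\label{e:MZ}
\frac1M\sum_{i=0}^{M-1}\Big|T\Big(\frac{y+i}M\Big)\Big|^q\asymp\int_0^1|T|^q
\end{equation}
uniformly in $M$ and $y$.

Identify $\Omega$ with the box $\{0,\dots,\ell-1\}^2\times\{0,\dots,L-1\}$. Given a function $v$ on $\Omega$, let $T$ be the trigonometric polynomial on $\T^3$ with coefficients $v$. Three applications of \eqref{e:MZ} show that $\|\widehat v\|_q\asymp\|T\|_{L^q(\T^3)}$. Also,
\begin{align*}
\int_0^1|T(x,\ell x,\ell^2x)|^qdx&=\int_0^1\frac1\ell\sum_{i=0}^{\ell-1}\Big|T\Big(\frac{y+i}\ell,y,\ell y\Big)\Big|^qdy\\
&\asymp\int_0^1\!\!\int_0^1|T(\theta,y,\ell y)|^q\,dy\,d\theta ,
\end{align*}
and repeating this step in the variable $y$ gives $\|T\|_{L^q(\T^3)}^q$ once more. The injection $(x_0,x_1,m)\mapsto1+x_0+\ell x_1+\ell^2m$ therefore preserves both norms in Lemma \ref{l:cone} up to constants. Since $\ell^2L\le5\ell^q$, we conclude that
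\[
B_q(N)\gtrsim\ell^{(q-2)/(2q)}\qquad\text{whenever }N\ge5\ell^q .
\]
For large $N$, Bertrand's postulate provides such a prime with $\ell\asymp N^{1/q}$. For bounded $N$ it is enough that $B_q(N)\ge1$.\qed

\medskip

The examples just constructed have coefficients $\pm1$, and they justify the claims of optimality made after Theorem \ref{t:main}. Let $2<q\le3$. If \eqref{e:r} held on $\Z$ for some $r\in[q,2q-2)$, even with a constant factor, then \eqref{e:gamma} would give an exponent smaller than $(q-2)/(2q^2)$, which is impossible.

Next, \eqref{e:peak} and $|\Lambda|\le\|D\|_q^2$ give $|\Lambda|^{1/q'}\lesssim N^{(q-2)/q^2}\|D\|_q$. So a bound $\|\widehat f\,\|_q\le C\|\,\widehat{|f|}\,\|_q^\vartheta\|f\|_{q'}^{1-\vartheta}$ would give the exponent $(1-\vartheta)(q-2)/q^2$ for our examples, and this forces $\vartheta\le1/2$.

The same conclusions hold on $\R^d$. One places the integers along a coordinate axis and replaces each point mass by a translate of a fixed smooth nonnegative bump of small support, which alters every norm involved by at most a constant factor.

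\section*{Proof of Theorem \ref{t:heat}}

Write $\eta=(q-2)/(2q^2)$ and $u=H_1*\mu$, so that $Q_q(1)=\|\widehat u\|_q$. Since $H_1\le2^{d/2}H_2$, Plancherel's theorem and H\"older's inequality give
\[
\|u\|_2\lesssim\|\widehat{H_1}\,\widehat u\|_2\lesssim\|\widehat u\|_q .
\]
Since $|\widehat\mu(\xi)|\ge\|\mu\|/2$ for $|\xi|\le1/(6R)$, we also have $\|u\|_1\lesssim R^{d/q}\|\widehat u\|_q$.

For $\xi_0\in\R^d$, let $f$ be the convolution of $H_1$ with the measure $e(-\xi_0\cdot x)\,d\mu(x)$. Then $|f|\le u$, and \eqref{e:CS} yields
\[
\int e^{-\pi q|\xi-\xi_0|^2}|\widehat\mu(\xi)|^q\,d\xi=\|\widehat f\,\|_q^q\lesssim R^{dq\eta}Q_q(1)^q .
\]
For $0<t\le1$, the function $t^{d/2}e^{-\pi qt|\xi|^2}$ is an average of translates of $e^{-\pi q|\xi|^2}$. Its integral against $|\widehat\mu|^q$ is $Q_q(t)^q$. Hence $Q_q(t)\lesssim R^{d\eta}Q_q(1)$.

In the other direction we may assume that $R$ is large. As $Q_q$ is multiplicative under tensor products, we may also assume that $d=1$. Take $N\asymp R$ with $N+1\le R$. The previous section provides disjoint sets $\Lambda_\pm\subset\{1,\dots,N\}$ such that, with $D_\pm=\sum_{\Lambda_\pm}e(-n\,\cdot)$, $D=D_++D_-$ and $F=D_+-D_-$, we have
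\[
\|F\|_{L^q(\T)}\gtrsim N^\eta\|D\|_{L^q(\T)} .
\]
Let
\[
\mu=\sum_{n\in\Lambda_+}\delta_n+\sum_{n\in\Lambda_-}\delta_{n+\epsilon}.
\]
As $\epsilon\to0$, the quantity $Q_q(1)^q$ tends to $\int e^{-\pi q\xi^2}|D(\xi)|^qd\xi\asymp\|D\|_{L^q(\T)}^q$. Meanwhile, since $D_\pm$ are periodic,
\begin{align*}
Q_q(\epsilon^2)^q&=\int e^{-\pi q\zeta^2}|D_+(\zeta/\epsilon)+e(-\zeta)D_-(\zeta/\epsilon)|^q\,d\zeta\\
&\longrightarrow\int e^{-\pi q\zeta^2}\|D_++e(-\zeta)D_-\|_{L^q(\T)}^q\,d\zeta .
\end{align*}
Now $D_++wD_-=\frac{1-w}2F+\frac{1+w}2D$. So for $1/4\le\zeta\le3/4$ the last norm is at least $2^{-1/2}\|F\|_q-\|D\|_q$, which is $\gtrsim N^\eta\|D\|_q$ when $N$ is large. Thus $Q_q(\epsilon^2)\gtrsim R^\eta Q_q(1)$ for small $\epsilon$.\qed

\section*{Proof of Theorem \ref{t:fail}}

Give a finite abelian group its uniform probability measure. For $\|v\|_2=1$ put $S(v)=-\sum|\widehat v|^2\log|\widehat v|^2$. The derivative of $\log\|\widehat v\|_q$ at $q=2$ is $-S(v)/4$, and $\|v\|_{q'}\le1$ for $q\ge2$. It therefore suffices to find $f$ with $\|f\|_2=1$ and $S(|f|)>2S(f)$.

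Fix a large prime $\ell\equiv1\pmod4$, with quadratic character $\chi$, and write $\tau=1/\ell$. For even $n$, let $G$ be the additive group of symmetric $n\times n$ matrices over $\Z_\ell$. We identify $G$ with its dual by means of $e(\operatorname{tr}(\xi X)/\ell)$. The congruence class of $X$ is determined by its corank $c$ and by the sign $\varepsilon$ obtained by applying $\chi$ to the discriminant of its nondegenerate part. We use the following classical counts, which come from the orders of the finite orthogonal groups (see \cite{Mac}).
\begin{itemize}
\item Each class of rank $j$ has $\asymp\ell^{nj-j(j-1)/2}$ elements.
\item The proportion of matrices of corank $c$ is $O(\tau^{c(c+1)/2})$, uniformly in $n$. As $n\to\infty$ it is shared equally between the two signs, and it tends to
\[
\pi_c=\pi_0\,\tau^{c(c+1)/2}\prod_{i=1}^c(1-\tau^i)^{-1},\qquad\text{where }\pi_0=1+O(\tau).
\]
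\end{itemize}

If $v$ is constant on classes then so is $\widehat v$. Let $m_j(v)$ be the sum of $|\widehat v|^2$ over the matrices of rank $j$. For $\|v\|_2=1$, the first count shows that
\[
S(v)\ge n\log\ell\sum_j\min(j,6)\,m_j(v)-O_\ell(1).
\]
If $m_j(v)=0$ for $j>5$ then also $S(v)\le n\log\ell\sum_jj\,m_j(v)+O(1)$. So it is enough to produce class functions $f$, with $m_j(f)=0$ for $j>5$ and with $\|f\|_2$ tending to a positive limit, such that
\begin{equation}\label{e:goal}
\liminf_{n\to\infty}\sum_j\min(j,6)\,m_j(|f|)>2\limsup_{n\to\infty}\sum_jj\,m_j(f).
\end{equation}

For $\lambda\ne0$, diagonalising $X$ gives
\[
g_\lambda(X):=\ell^{-n/2}\sum_{y\in\Z_\ell^n}e(\lambda y^TXy/\ell)=\ell^{c/2}\chi(\lambda)^c\,\varepsilon .
\]
Consider a product $g_{\lambda_1}\cdots g_{\lambda_j}$. Its Fourier transform is positive on the class of $\operatorname{diag}(\lambda_1,\dots,\lambda_j,0,\dots,0)$, and is otherwise supported on matrices of rank less than $j$.

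Let $\theta=(g_1-g_\lambda)/2$ with $\chi(\lambda)=-1$. Thus $\theta=\ell^{c/2}\varepsilon$ when $c$ is odd, and $\theta=0$ when $c$ is even. We take
\[
f=\theta\,P(g_1^2)=\theta\,P(\ell^c),
\]
where $P$ is the quadratic polynomial with
\[
P(\ell)=(\ell\pi_1)^{-1/2},\qquad P(\ell^3)=0,\qquad P(\ell^5)=\tfrac\tau4(\ell^5\pi_5)^{-1/2}.
\]
Then $m_j(f)=0$ for $j>5$.

From now on, norms are understood in the limit $n\to\infty$. Lagrange interpolation gives $|P(x)|=O(\tau^6x^2)$ for $x\ge\ell^7$, so the coranks $c\ge7$ contribute $O(\tau^5)$ to $\|f\|_2^2$. Hence
\[
\|f\|_2^2=1+\tfrac1{16}\tau^2+O(\tau^3)\qquad\text{and}\qquad\|f-P(\ell)\theta\|_2^2=\tfrac1{16}\tau^2+O(\tau^3).
\]
Since $\widehat\theta$ is supported on rank at most $1$, it follows that
\begin{equation}\label{e:flevel}
\limsup_{n\to\infty}\sum_jj\,m_j(f)\le\|f\|_2^2+4\|f-P(\ell)\theta\|_2^2=1+\tfrac5{16}\tau^2+O(\tau^3).
\end{equation}

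To treat $|f|$, let $\sigma_c$ be the density that spreads mass $1/2$ uniformly over each of the two classes of corank $c$. These densities have disjoint supports, and $\|\sigma_c\|_2^2=1/\pi_c$. For $k=0,1,2$ define
\[
\phi_k=\sum_{i=0}^k\alpha_i(\sigma_{2i+1}-\sigma_{2i}),\qquad\text{where }\sum_{i=0}^k\alpha_iz^i=\prod_{i=1}^k(1-\tau^{2i}z).
\]
Each $\sigma_c$ is orthogonal to any product of an odd number of the $g_\lambda$. A product of $2i$ of them equals $\ell^{ic}(\pm1)^c$, and $\phi_k$ is orthogonal to this for $1\le i\le k$. It is also orthogonal to the constants. By induction on the rank, $\widehat{\phi_k}$ vanishes on all matrices of rank at most $2k+1$. Consequently
\[
\sum_j\min(j,6)\,m_j(|f|)\ge2\sum_{k=0}^2\ \sum_{j\ge2k+2}m_j(|f|)\ge2\sum_{k=0}^2\frac{\langle|f|,\phi_k\rangle^2}{\|\phi_k\|_2^2}.
\]
On the coranks $c\le5$, the function $|f|$ vanishes except for the value $\pi_1^{-1/2}$ at $c=1$ and the value $\frac\tau4\pi_5^{-1/2}$ at $c=5$. For $k=0,1,2$ the formula for $\pi_c$ therefore gives, respectively,
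\begin{align*}
\pi_1^{1/2}\langle|f|,\phi_k\rangle&=1,&&1,&&\tfrac54+O(\tau),\\
\pi_1\|\phi_k\|_2^2&=(1-\tau)^{-1},&&\tau^{-1}+1+O(\tau),&&\tau^{-2}(1+O(\tau)).
\end{align*}
The three quotients add up to
\[
(1-\tau)+(\tau-\tau^2)+\tfrac{25}{16}\tau^2+O(\tau^3)=1+\tfrac9{16}\tau^2+O(\tau^3).
\]
Comparing this with \eqref{e:flevel} proves \eqref{e:goal} once $\ell$ is large.\qed

\section*{Appendix: The case $q\ge3$}

The following is a small refinement of \eqref{e:maj}.

\begin{lemma}\label{l:even}
If $j\in\N$, $2\le q\le2j$ and $|\nu|\le\mu$, then $\|\widehat\nu\|_{2j}^{2j}\le\|\nu\|^{2j-q}\|\widehat\mu\|_q^q$.
\end{lemma}
\begin{proof}
Assume that $\|\nu\|=1$ and put $\nu_0=|\nu|$. Let $W=|\widehat\varphi|^2$, where $\varphi\in C_c(G)$ is nonnegative and has integral $1$. Then $W$ is integrable, $0\le W\le1$, and the inverse Fourier transform of $W$ is nonnegative. So if we expand $\int W|\widehat\nu|^{2j}$ as an integral over $G^{2j}$, it can only increase when every copy of $\nu$ is replaced by $\nu_0$. It increases again when one of those copies is replaced by $\mu$. Hence
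\[
\int W|\widehat\nu|^{2j}\le\int W|\widehat{\nu_0}|^{2j}\le\int W|\widehat{\nu_0}|^{2j-1}|\widehat\mu|\le\|\widehat\mu\|_q\Big(\int W|\widehat{\nu_0}|^{2j}\Big)^{1/q'} .
\]
The last step uses H\"older's inequality together with $|\widehat{\nu_0}|\le1$ and $(2j-1)q'\ge2j$. It follows that $\int W|\widehat\nu|^{2j}\le\|\widehat\mu\|_q^q$. Now let $\varphi$ run through an approximate identity, so that $W\to1$ uniformly on compact sets.
\end{proof}

When $q\ge3$ the interval $[q,2q-2]$ contains an even integer $2j$. Since $|\widehat\nu|\le\|\nu\|$, Lemma \ref{l:even} gives \eqref{e:ST} for all such $q$.

\begin{thebibliography}{99}
\bibitem{Bac} G. F. Bachelis, \emph{On the upper and lower majorant properties in $L^p(G)$}, Quart. J. Math. \textbf{24} (1973).
\bibitem{BS} J.-G. Bak and A. Seeger, \emph{Extensions of the Stein--Tomas theorem}, Math. Res. Lett. \textbf{18} (2011).
\bibitem{Bec} W. Beckner, \emph{Inequalities in Fourier analysis}, Ann. of Math. \textbf{102} (1975).
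\bibitem{BBC} J. Bennett, N. Bez and A. Carbery, \emph{Heat-flow monotonicity related to the Hausdorff--Young inequality}, Bull. Lond. Math. Soc. \textbf{41} (2009).
\bibitem{Boas} R. P. Boas, \emph{Majorant problems for trigonometric series}, J. Analyse Math. \textbf{10} (1962/63).
\bibitem{GR} B. Green and I. Z. Ruzsa, \emph{On the Hardy--Littlewood majorant problem}, Math. Proc. Cambridge Philos. Soc. \textbf{137} (2004).
\bibitem{GM} L. Guth and J. Maynard, \emph{New large value estimates for Dirichlet polynomials}, arXiv:2405.20552.
\bibitem{HL} G. H. Hardy and J. E. Littlewood, \emph{Notes on the theory of series (XIX): a problem concerning majorants of Fourier series}, Quart. J. Math. \textbf{6} (1935).
\bibitem{HB} D. R. Heath-Brown, \emph{Zero density estimates for the Riemann zeta-function and Dirichlet $L$-functions}, J. London Math. Soc. \textbf{19} (1979).
\bibitem{IV} P. Ivanisvili and A. Volberg, \emph{From discrete flow of Beckner to continuous flow of Janson in complex hypercontractivity}, J. Funct. Anal. \textbf{276} (2019).
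\bibitem{J} S. Janson, \emph{On complex hypercontractivity}, J. Funct. Anal. \textbf{151} (1997).
\bibitem{Mac} J. MacWilliams, \emph{Orthogonal matrices over finite fields}, Amer. Math. Monthly \textbf{76} (1969).
\bibitem{Mit} T. Mitsis, \emph{A Stein--Tomas restriction theorem for general measures}, Publ. Math. Debrecen \textbf{60} (2002).
\bibitem{M1} G. Mockenhaupt, \emph{Bounds in Lebesgue spaces of oscillatory integral operators}, Habilitationsschrift, Siegen, 1996.
\bibitem{M2} G. Mockenhaupt, \emph{Salem sets and restriction properties of Fourier transforms}, Geom. Funct. Anal. \textbf{10} (2000).
\bibitem{MS} G. Mockenhaupt and W. Schlag, \emph{On the Hardy--Littlewood majorant problem for random sets}, J. Funct. Anal. \textbf{256} (2009).
\bibitem{MT} G. Mockenhaupt and T. Tao, \emph{Restriction and Kakeya phenomena for finite fields}, Duke Math. J. \textbf{121} (2004).
\bibitem{QX} H. Qiu and X. Xiong, \emph{Noncommutative sharp Hausdorff--Young inequalities}, arXiv:2609.10424.
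\bibitem{T} P. A. Tomas, \emph{A restriction theorem for the Fourier transform}, Bull. Amer. Math. Soc. \textbf{81} (1975).
\bibitem{Z} A. Zygmund, \emph{Trigonometric series}, Vol. II, Cambridge University Press, 1959.
\end{thebibliography}

\end{document}
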